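\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{A Subexponential Bound For Families Without Weak Delta-Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{weak $\Delta$-system} of size $k$ consists of $k$ distinct sets whose pairwise intersections have a common cardinality. We prove that if a family $\mathcal{F}$ of subsets of $\{1,\dots,n\}$ has no weak $\Delta$-system of size $k$, then
\[
|\mathcal{F}|\leq\exp\left(C\sqrt{k}\,n^{3/4}\log^{2}n\right)
\]
for an absolute constant $C$. Thus $|\mathcal{F}|\leq(1+o(1))^{n}$ for every fixed $k$, which determines the exponential growth rate in a problem of Erd\H{o}s and Szemer\'{e}di. The best previous bound for $k=3$ was $(1.76055+o(1))^{n}$.
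\end{abstract}

\maketitle

\section{Introduction}

Let $k\geq3$. Following Erd\H{o}s and Rado \cite{ER}, we call $k$ distinct sets a \emph{sunflower}, or a \emph{$\Delta$-system}, when their pairwise intersections coincide. Erd\H{o}s and Szemer\'{e}di \cite{ES} conjectured that a family of subsets of $\{1,\dots,n\}$ with no sunflower of size $k$ must be exponentially smaller than $2^{n}$. For $k=3$ this follows from the polynomial method \cite{EG,NS}, and Buci\'{c}, He and Lee \cite{BHL} recently proved it for all $k$. Such families can nevertheless be exponentially large \cite{DEGKM}.

If the pairwise intersections are only required to have equal cardinalities, the $k$ sets form a \emph{weak $\Delta$-system}, a notion due to Erd\H{o}s, Milner and Rado \cite{EMR}. Write $G_{k}(n)$ for the maximum number of subsets of $\{1,\dots,n\}$ no $k$ of which form a weak $\Delta$-system. The problem of estimating $G_{k}(n)$ also goes back to \cite{ES}. The largest known construction, by Kostochka and R\"{o}dl \cite{KR}, gives
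\begin{equation}
G_{k}(n)\geq k^{c(n\log n)^{1/3}}.\label{eq:lower}
\end{equation}
The known upper bounds are exponential, and are conveniently stated in terms of
\[
\beta_{k}=\limsup_{n\rightarrow\infty}G_{k}(n)^{1/n}.
\]
Frankl and R\"{o}dl \cite{FR} showed that $\beta_{k}<2$. Naslund \cite{N} bounded $\beta_{3}$ by two thirds of the capset capacity, and so obtained $\beta_{3}\leq1.8367\ldots$ from the theorem of Ellenberg and Gijswijt \cite{EG}. Kupavskii, Sagdeev and Zakharov \cite{KSZ} proved that $\beta_{k}\leq2((1+\sqrt{2})/2)^{-1/k}$ for all $k$. Most recently, Costa and Della Fiore \cite[Theorem 2.4]{CDF} showed that
\[
\beta_{3}<1.760550\qquad\text{and}\qquad\beta_{4}<1.879130.
\]
We prove that $\beta_{k}=1$ for every $k$, with a power saving in the exponent.

\begin{thm}
\label{thm:main}There is an absolute constant $C$ such that for all $k\geq3$ and $n\geq2$,
\[
G_{k}(n)\leq\exp\left(C\sqrt{k}\,n^{3/4}\log^{2}n\right).
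\]
\end{thm}

The bound is $2^{o(n)}$ as long as $k=o(\sqrt{n}/\log^{4}n)$. For fixed $k$, Theorem \ref{thm:main} and (\ref{eq:lower}) place $\log G_{k}(n)$ between $n^{1/3}$ and $n^{3/4+o(1)}$. We do not determine the correct power of $n$.

As in \cite{N}, we pass to a problem about distances. Call a set of points \emph{equidistant} if all distances between distinct points of the set are equal.

\begin{thm}
\label{thm:equidistant}There is an absolute constant $C$ with the following property. If $k\geq3$, $n\geq2$, and $A\subset\{0,1\}^{n}$ has no equidistant subset of size $k$, then $|A|\leq\exp(C\sqrt{k}\,n^{3/4}\log^{2}n)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:equidistant}]
Identify sets with their indicator vectors, and split a family with no weak $\Delta$-system of size $k$ into $n+1$ layers by cardinality. For $x,y$ in the layer of $w$-element sets we have $\|x-y\|^{2}=2w-2\langle x,y\rangle$, so $k$ equidistant points in one layer would be a weak $\Delta$-system. Apply Theorem \ref{thm:equidistant} to each layer, and absorb the factor $n+1$ by increasing $C$.
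\end{proof}

The proof of Theorem \ref{thm:equidistant} rests on the neighborhood argument of Ramsey theory \cite{ESz}. Restricting a set to the points at a given distance from one of its members lowers the clique number for that distance. Doing this for all $n$ possible distances is too expensive. We find a list of only $n^{3/4+o(1)}$ distances which occur frequently in every large set, once the set is given a suitable probability measure, and we run the argument on that list alone. Section \ref{sec:stable} constructs these measures and studies their distance distributions. Section \ref{sec:final} produces the list and finishes the proof.

\section{Stable Measures On $\{0,1\}^{n}$}\label{sec:stable}

We choose a measure by maximizing a difference of two entropies. Maximality yields Poincar\'{e} and transportation inequalities, and these let us compare the measure with a Gaussian. The outcome is Theorem \ref{thm:fourier}, a bound for the Fourier transform of the distance distribution.

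Several ideas here have precedents. Obtaining concentration by optimizing an entropy functional is in the spirit of Austin \cite{A}, and of the passage to spread families in \cite{ALWZ}. The link between Poincar\'{e} inequalities and a central limit theorem for inner products was studied for log-concave measures by Jiang, Lee and Vempala \cite{JLV}. Lemmas \ref{lem:cumulants} and \ref{lem:wasserstein} use two classical tools, Appell polynomials and the cumulant expansion of Stein's identity \cite{B}; see \cite{BK,DK} for recent uses in high dimension.

Throughout the rest of the paper, $n$ exceeds a large absolute constant, $\lambda\in[1,n]$ is a parameter, and logarithms are natural. The norm of a vector or tensor is the square root of the sum of the squares of all its entries. We write $H$ for Shannon entropy, $D(\cdot\|\cdot)$ for relative entropy, and $W_{2}$ for the quadratic Wasserstein distance.

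Let $\eta$ be a standard Gaussian vector in $\R^{n}$, independent of all other variables. Let $\gamma_{a}$ be the density of $\sqrt{a}\,\eta$, and put $P_{a}g(x)=\E g(x+\sqrt{a}\,\eta)$. The operator $P_{a}$ is a degree-preserving bijection on polynomials. For smooth $g$ with polynomially bounded derivatives, Parseval's identity for Hermite polynomials reads
\begin{equation}
\E g(x+\sqrt{a}\,\eta)^{2}=\sum_{j\geq0}\frac{a^{j}}{j!}\|\nabla^{j}P_{a}g(x)\|^{2},\label{eq:hermite}
\end{equation}
and the Gaussian Poincar\'{e} inequality reads $\Var g(x+\sqrt{a}\,\eta)\leq a\,\E\|\nabla g(x+\sqrt{a}\,\eta)\|^{2}$. If $\Gamma$ is a nondegenerate Gaussian measure with covariance at most $bI$, the inequalities of Talagrand and Gross state that for probability measures $\pi$,
\begin{equation}
W_{2}(\pi,\Gamma)^{2}\leq2b\,D(\pi\|\Gamma)\leq b^{2}\int\Big\|\nabla\log\frac{d\pi}{d\Gamma}\Big\|^{2}d\pi,\label{eq:talagrand}
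\end{equation}
where for the second inequality $\pi$ has a smooth positive density. See \cite{BGL} for these facts.

A \emph{state} is a positive semidefinite operator $\rho$ of trace $1$ on $L^{2}(\R^{n})$. All our states have finite rank. Put
\[
S(\rho)=-\tr\rho\log\rho,\qquad D(\rho\|\rho')=\tr\rho(\log\rho-\log\rho').
\]
A \emph{measurement} is a projection-valued measure $\Pi$, and its \emph{outcome} in the state $\rho$ is a random variable with law $\tr(\rho\,\Pi(\cdot))$. We need two standard theorems \cite{OP}. By \emph{subadditivity}, the entropy $S$ of a state on a tensor product is at most the sum of the entropies of its marginals. By \emph{monotonicity}, the relative entropy between the outcome laws of a measurement in the states $\rho$ and $\rho'$ is at most $D(\rho\|\rho')$. In particular $D(\rho\|\rho')\geq0$.

For $x\in\R^{n}$ define the unit vector $e_{x}\in L^{2}(\R^{n})$ by $e_{x}(z)=\sqrt{\gamma_{\lambda}(z-x)}$. These vectors are linearly independent, and
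\begin{equation}
e_{x}(z)e_{y}(z)=\langle e_{x},e_{y}\rangle\,\gamma_{\lambda}\Big(z-\frac{x+y}{2}\Big),\qquad\langle e_{x},e_{y}\rangle=e^{-\|x-y\|^{2}/(8\lambda)}.\label{eq:overlap}
\end{equation}
For a finitely supported probability measure $\nu$ on $\R^{n}$, let
\[
\rho_{\nu}=\sum_{x}\nu(x)\,e_{x}e_{x}^{*},\qquad\Phi(\nu)=H(\nu)-2S(\rho_{\nu}).
\]
For nonempty $B\subset\{0,1\}^{n}$, let $V(B)$ be the maximum of $\Phi$ over probability measures on $B$. We call a finitely supported probability measure $\mu$ \emph{stable} if
\begin{equation}
D(\rho_{\nu}\|\rho_{\mu})\leq\tfrac{1}{2}D(\nu\|\mu)\label{eq:stable}
\end{equation}
for every probability measure $\nu$ on the support of $\mu$.

\begin{lem}
\label{lem:potential}We have $V(B)\geq\log|B|-(n\log n)/\lambda$. If $\mu$ attains $V(B)$, then $\mu$ is stable, and every $B'\subset B$ with $\mu(B')>0$ satisfies
\begin{equation}
V(B')\geq V(B)+\log\mu(B').\label{eq:restriction}
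\end{equation}
\end{lem}

\begin{proof}
Let $\nu$ be uniform on $B$, and view $L^{2}(\R^{n})$ as $L^{2}(\R)^{\otimes n}$. Each marginal of $\rho_{\nu}$ is a mixture of the projections onto two unit vectors with inner product $e^{-1/(8\lambda)}$. Testing it on their normalized sum shows that it has an eigenvalue of at least $(1+e^{-1/(8\lambda)})/2\geq1-1/(16\lambda)$. Its rank is at most two, so subadditivity gives
\[
2S(\rho_{\nu})\leq\frac{n}{8\lambda}\log(16e\lambda)\leq\frac{n\log n}{\lambda}.
\]
This proves the first claim.

Now let $\mu$ attain $V(B)$, and work in the span of the $e_{x}$ with $\mu(x)>0$, on which $\rho_{\mu}$ is positive definite. For $\nu$ on the support of $\mu$,
\[
\Phi(\nu)=\sum_{x}\nu(x)\big(2\langle e_{x},(\log\rho_{\mu})e_{x}\rangle-\log\mu(x)\big)-D(\nu\|\mu)+2D(\rho_{\nu}\|\rho_{\mu}).
\]
The point $\mu$ is interior to the simplex of such $\nu$. Both relative entropies are smooth near $\mu$ and minimized there, while $\Phi$ is maximized there. So the sum, which is linear in $\nu$, has zero derivative along the simplex and is constant. Hence
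\[
\Phi(\nu)=\Phi(\mu)-D(\nu\|\mu)+2D(\rho_{\nu}\|\rho_{\mu}).
\]
Since $\Phi(\nu)\leq\Phi(\mu)$, we obtain (\ref{eq:stable}). Taking $\nu=\mu(\,\cdot\mid B')$, for which $D(\nu\|\mu)=-\log\mu(B')$, we obtain (\ref{eq:restriction}).
\end{proof}

For the remainder of this section, fix a stable measure $\mu$ on $\{0,1\}^{n}$, and let $X,Y,Y'$ be independent samples from it. Isometries of $\R^{n}$ act unitarily on $L^{2}(\R^{n})$ and preserve stability. After applying one, we may assume that $\E X=0$ and that the covariance matrix $\Sigma$ of $X$ is diagonal, with entries $s_{1}\geq\dots\geq s_{n}\geq0$. Put
\[
R=\sum_{i}s_{i}\leq\frac{n}{4},\qquad\sigma=\Big(\sum_{i}s_{i}^{2}\Big)^{1/2}\geq\frac{R}{\sqrt{n}}.
\]
Let $\mu_{a}$ be the law of $Z_{a}=X+\sqrt{a}\,\eta$, and let $\Gamma_{a}$ be the centered Gaussian measure with the same covariance $\Sigma+aI$.

\begin{lem}
\label{lem:poincare}For smooth real $g$ with polynomially bounded derivatives,
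\begin{equation}
\Var g(Z_{\lambda})\leq2\lambda\,\E\|\nabla g(Z_{\lambda})\|^{2}.\label{eq:poincare}
\end{equation}
For $r\geq2$ and every real polynomial $h$ of degree at most $r$,
\begin{equation}
\Var h(X)\leq\sum_{j=1}^{r-1}\frac{\lambda^{j}}{j!}\,\E\|\nabla^{j}h(X)\|^{2}.\label{eq:polynomial}
\end{equation}
In particular, $s_{1}\leq\lambda$.
\end{lem}

The absence of a term $j=r$ in (\ref{eq:polynomial}) is our reason for working with states, and not merely with the laws $\mu_{a}$.

\begin{proof}
Let $\omega$ be the outcome of a measurement in the random state $e_{X}e_{X}^{*}$, and let $f$ be a real function with $\E f(X)=0$. Replacing $\mu$ by $(1+\varepsilon f)\mu$ multiplies the law of $\omega$ by $1+\varepsilon\,\E[f(X)\mid\omega]$. Combine (\ref{eq:stable}) with monotonicity, and compare the terms of order $\varepsilon^{2}$, to get
\[
\E\big(\E[f(X)\mid\omega]^{2}\big)\leq\tfrac{1}{2}\E f(X)^{2}.
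\]
Given a square-integrable $g(\omega)$, take $f(X)=\E[g(\omega)\mid X]-\E g(\omega)$. Then
\[
\E f(X)^{2}=\E[f(X)g(\omega)]\leq\big(\tfrac{1}{2}\E f(X)^{2}\cdot\Var g(\omega)\big)^{1/2},
\]
so $\E f(X)^{2}\leq\frac{1}{2}\Var g(\omega)$. By the law of total variance,
\begin{equation}
\Var\big(\E[g(\omega)\mid X]\big)\leq\E\Var\big(g(\omega)\mid X\big).\label{eq:variance}
\end{equation}
The \emph{position measurement}, in which $\Pi(E)$ is multiplication by the indicator of $E\subset\R^{n}$, has outcome $Z_{\lambda}$. Thus $\Var g(Z_{\lambda})\leq2\,\E\Var(g(Z_{\lambda})\mid X)$, and the Gaussian Poincar\'{e} inequality gives (\ref{eq:poincare}).

For (\ref{eq:polynomial}), consider the symmetric polynomial
\[
F(y,x)=\frac{2^{r}h((x+y)/2)-h(x)-h(y)}{2^{r}-2},
\]
which satisfies $F(x,x)=h(x)$. Let $\mathcal{H}$ be the span of the $e_{x}$ with $x$ in the support of $\mu$. Define a symmetric operator $O$ on $\mathcal{H}$ by
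\[
\langle e_{y},Oe_{x}\rangle=F(y,x)\langle e_{y},e_{x}\rangle
\]
for $x,y$ in the support, and extend it by zero on $\mathcal{H}^{\perp}$. Let $q_{x}$ be the polynomial with $P_{\lambda}q_{x}(z)=F(2z-x,x)$. By (\ref{eq:overlap}) we have $\langle e_{y},q_{x}e_{x}\rangle=F(y,x)\langle e_{y},e_{x}\rangle$, so $Oe_{x}$ is the orthogonal projection of $q_{x}e_{x}$ onto $\mathcal{H}$. Therefore (\ref{eq:hermite}) gives
\[
\|Oe_{x}\|^{2}\leq\E q_{x}(x+\sqrt{\lambda}\,\eta)^{2}=h(x)^{2}+\sum_{j=1}^{r}\frac{\lambda^{j}}{j!}\Big(\frac{2^{r}-2^{j}}{2^{r}-2}\Big)^{2}\|\nabla^{j}h(x)\|^{2}.
\]
The fraction in parentheses lies in $[0,1]$ and vanishes for $j=r$. Use the spectral measure of $O$ as the measurement. Given $X=x$, the outcome has mean $h(x)$ and second moment $\|Oe_{x}\|^{2}$, so (\ref{eq:variance}) implies (\ref{eq:polynomial}). The last claim is the case $h(x)=x_{1}$, $r=2$.
\end{proof}

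The proof of the next lemma is a discrete form of the argument of Otto and Villani \cite{OV}.

\begin{lem}
\label{lem:transport}If $a\geq\lambda$, then $W_{2}(\pi,\mu_{a})^{2}\leq24a\,D(\pi\|\mu_{a})$ for every probability measure $\pi$ on $\R^{n}$.
\end{lem}

\begin{proof}
Suppose that $\delta=D(\pi\|\mu_{a})$ is finite. Sample $z$ from $\pi$, and then sample $x$ from the conditional law of $X$ given $Z_{a}=z$. Let $\nu$ be the law of $x$, and let $\pi_{x}$ be the conditional law of $z$ given $x$. By the chain rule,
\[
\delta=D(\nu\|\mu)+\sum_{x}\nu(x)D\big(\pi_{x}\,\|\,\gamma_{a}(\cdot-x)\big).
\]
Put $\pi'=\nu*\gamma_{a}$. Applying (\ref{eq:talagrand}) to each $\pi_{x}$ gives $W_{2}(\pi,\pi')^{2}\leq2a\delta$. Convolution does not increase relative entropy, so monotonicity for the position measurement and (\ref{eq:stable}) give
\[
D(\pi'\|\mu_{a})\leq D(\nu*\gamma_{\lambda}\|\mu_{\lambda})\leq\tfrac{1}{2}D(\nu\|\mu)\leq\delta/2.
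\]
Iterate the map $\pi\mapsto\pi'$. The successive measures $\nu$ converge to $\mu$ on a finite set, so the iterates converge to $\mu_{a}$ in $W_{2}$. Hence
\[
W_{2}(\pi,\mu_{a})\leq\sqrt{2a\delta}\,\sum_{j\geq0}2^{-j/2}\leq\sqrt{24a\delta}.\qedhere
\]
\end{proof}

Let $\psi(v)=\E e^{\langle v,X\rangle}$, and let $\kappa_{j}=\nabla^{j}\log\psi(0)$ be the $j$th cumulant tensor, so that $\kappa_{1}=0$ and $\kappa_{2}=\Sigma$. Comparing Taylor coefficients in $\partial_{i}\psi=\psi\,\partial_{i}\log\psi$ shows that every polynomial $g$ satisfies
\begin{equation}
\E[X_{i}g(X)]=\sum_{j\geq1}\frac{1}{j!}\big\langle\kappa_{j+1}(i,\cdot),\E\nabla^{j}g(X)\big\rangle.\label{eq:stein}
\end{equation}
Also, the map $g\mapsto(\E\nabla^{l}g(X))_{0\leq l\leq j}$ is triangular with respect to degree. It is therefore a bijection from polynomials of degree at most $j$ to sequences of symmetric tensors of orders $0,\dots,j$.

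\begin{lem}
\label{lem:cumulants}For $j\geq2$ we have $\|\kappa_{j+1}\|^{2}\leq(j+1)(j!)^{2}(2\lambda)^{j-1}\sigma^{2}$.
\end{lem}

\begin{proof}
Fix $i$. Let $T_{i}$ be the symmetric tensor of order $j$ that agrees with $\kappa_{j+1}(i,\cdot)$ when all indices are at least $i$, and is zero elsewhere. Let $g$ be the polynomial of degree at most $j$ with $\nabla^{j}g=T_{i}$ and $\E\nabla^{l}g(X)=0$ for $0\leq l<j$. Put $b_{l}=\lambda^{l}\,\E\|\nabla^{l}g(X)\|^{2}$.

For $l\leq j-2$, applying (\ref{eq:polynomial}) with $r=j-l$ to each entry of $\nabla^{l}g$ gives
\[
b_{l}\leq b_{l+1}+\dots+b_{j-1}.
\]
Thus $b_{0}\leq2^{j-1}b_{j-1}$. Since $\E X=0$, we have $\nabla^{j-1}g(x)=T_{i}(x,\cdot)$. This involves only coordinates of variance at most $s_{i}$, and the coordinates are uncorrelated, so $b_{j-1}\leq\lambda^{j-1}s_{i}\|T_{i}\|^{2}$. By (\ref{eq:stein}) and the Cauchy--Schwarz inequality,
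\[
\|T_{i}\|^{2}=j!\,\E[X_{i}g(X)]\leq j!\sqrt{s_{i}b_{0}}\leq j!\,(2\lambda)^{(j-1)/2}s_{i}\|T_{i}\|.
\]
Finally, the smallest index of an entry of $\kappa_{j+1}$ occupies one of $j+1$ positions, so by symmetry $\|\kappa_{j+1}\|^{2}\leq(j+1)\sum_{i}\|T_{i}\|^{2}$.
\end{proof}

\begin{lem}
\label{lem:wasserstein}If $a\geq20\lambda\log n$, then $W_{2}(\mu_{a},\Gamma_{a})\leq14\sqrt{\lambda}\,\sigma/a+2$.
\end{lem}

\begin{proof}
Let $M=\Sigma+aI$, let $p$ be the density of $\mu_{a}$, and put
\[
\xi(z)=\nabla\log\frac{d\mu_{a}}{d\Gamma_{a}}(z)=\nabla\log p(z)+M^{-1}z,\qquad\mathcal{J}=\E\|\xi(Z_{a})\|^{2}.
\]
We have $a\nabla\log p(z)=\E[X\mid Z_{a}=z]-z$, and $X$ takes finitely many values. So $\xi$ is smooth and all its derivatives of positive order are bounded. Let $u=P_{a}\xi$. Integrating by parts, first against $p$ and then in the Gaussian variable $\eta$, we find
\begin{align}
a\mathcal{J}\leq\E\langle M\xi(Z_{a}),\xi(Z_{a})\rangle & =\E\langle Z_{a},\xi(Z_{a})\rangle-\E\tr\big(M\nabla\xi(Z_{a})\big)\nonumber \\
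 & =\E\langle X,u(X)\rangle-\tr\big(\Sigma\,\E\nabla u(X)\big).\label{eq:fisher}
\end{align}

Let $m=\lceil\log n\rceil$, so that $a\geq10\lambda m$. Choose a polynomial vector field $q$ of degree less than $m$ with $\E\nabla^{j}q(X)=\E\nabla^{j}u(X)$ for $0\leq j<m$. The field $v=P_{a-\lambda}\xi-P_{\lambda}^{-1}q$ satisfies $P_{\lambda}v=u-q$, and hence $\E\nabla^{j}v(Z_{\lambda})=0$ for $0\leq j<m$. By Jensen's inequality, $m$ applications of (\ref{eq:poincare}), and (\ref{eq:hermite}),
\begin{align*}
\E\|(u-q)(X)\|^{2}\leq\E\|v(Z_{\lambda})\|^{2} & \leq(2\lambda)^{m}\,\E\|\nabla^{m}P_{a-\lambda}\xi(Z_{\lambda})\|^{2}\\
 & \leq m!\Big(\frac{2\lambda}{a-\lambda}\Big)^{m}\mathcal{J}\leq\frac{\mathcal{J}}{n}.
\end{align*}
As $\E\|X\|^{2}\leq n$, replacing $u$ by $q$ changes the right side of (\ref{eq:fisher}) by at most $\sqrt{\mathcal{J}}$. Now apply (\ref{eq:stein}) to the coordinates of $q$. The term $j=1$ cancels the trace, leaving
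\[
a\mathcal{J}\leq\sqrt{\mathcal{J}}+\sum_{j=2}^{m-1}\frac{1}{j!}\|\kappa_{j+1}\|\,\|\E\nabla^{j}u(X)\|.
\]
By (\ref{eq:hermite}), $\|\E\nabla^{j}u(X)\|^{2}\leq j!\,a^{-j}\mathcal{J}$. Lemma \ref{lem:cumulants} then gives
\[
a\sqrt{\mathcal{J}}\leq1+\sigma\sum_{j=2}^{m-1}\Big(\frac{(j+1)!\,(2\lambda)^{j-1}}{a^{j}}\Big)^{1/2}\leq1+\frac{7\sqrt{\lambda}\,\sigma}{a},
\]
because the first summand is $\sqrt{12\lambda}/a$ and consecutive summands have ratio at most $\sqrt{2m\lambda/a}<1/2$. Since $M\preceq2aI$, (\ref{eq:talagrand}) shows that $W_{2}(\mu_{a},\Gamma_{a})\leq2a\sqrt{\mathcal{J}}$.
\end{proof}

We convert this into an $L^{2}$ comparison, using a Harnack inequality in the manner of Wang \cite{W}.

\begin{lem}
\label{lem:comparison}There is an absolute constant $C_{0}$ such that for $L\geq1000\lambda\log n$ and all complex-valued $g\in L^{2}(\Gamma_{L})$,
\begin{equation}
\E|P_{L}g(X)|^{2}\leq\Lambda(L)\int|g|^{2}d\Gamma_{L},\qquad\text{where }\Lambda(L)=\exp\Big(1+\frac{C_{0}\lambda\sigma^{2}}{L^{3}}\Big).\label{eq:comparison}
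\end{equation}
Moreover, put $Q(y)=\langle y,\Sigma y\rangle$. For every symmetric matrix $T$ with $0\preceq T\preceq I/(2L)$ and every complex function $F$ on the support of $\mu$,
\begin{equation}
\E\big[F(Y)\overline{F(Y')}e^{\langle Y,TY'\rangle}\big]\leq\Lambda(L)\,\E\big[|F(Y)|^{2}e^{Q(Y)/L^{2}}\big].\label{eq:dual}
\end{equation}
\end{lem}

\begin{proof}
Since $|P_{L}g|\leq P_{L}|g|$, a limiting argument reduces (\ref{eq:comparison}) to the case where $g$ lies between two positive constants. Put $a=L/50$ and $b=49a$. By Jensen's inequality,
\[
\E\big(P_{L}g(X)\big)^{2}\leq K,\qquad\text{where }K=\int(P_{b}g)^{2}d\mu_{a}.
\]
The Cauchy--Schwarz inequality shows that for all $z,z'$,
\[
\big(P_{b}g(z)\big)^{2}\leq e^{\|z-z'\|^{2}/b}\,P_{b}(g^{2})(z').
\]
Let $\pi=K^{-1}(P_{b}g)^{2}\mu_{a}$. Take logarithms in the last inequality, average over an optimal coupling of $\pi$ and $\Gamma_{a}$, and use Jensen's inequality again. This gives
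\[
\log K=\int\log\big((P_{b}g)^{2}\big)d\pi-D(\pi\|\mu_{a})\leq\log\int g^{2}d\Gamma_{L}+\frac{W_{2}(\pi,\Gamma_{a})^{2}}{b}-D(\pi\|\mu_{a}).
\]
By Lemma \ref{lem:transport}, $W_{2}(\pi,\Gamma_{a})^{2}\leq48a\,D(\pi\|\mu_{a})+2W_{2}(\mu_{a},\Gamma_{a})^{2}$. The last two terms in the display therefore sum to at most $2W_{2}(\mu_{a},\Gamma_{a})^{2}/b$, which is at most $16\lambda\sigma^{2}/a^{3}+1$ by Lemma \ref{lem:wasserstein}. This proves (\ref{eq:comparison}).

Write $\Gamma_{L}(z)$ for the density of $\Gamma_{L}$. The adjoint of $P_{L}:L^{2}(\Gamma_{L})\rightarrow L^{2}(\mu)$ sends $f$ to $\E[f(Y)\gamma_{L}(z-Y)]/\Gamma_{L}(z)$. It has the same norm as $P_{L}$, so
\[
\E\big[f(Y)\overline{f(Y')}\mathcal{K}(Y,Y')\big]\leq\Lambda(L)\,\E|f(Y)|^{2},\qquad\mathcal{K}(y,y')=\int\frac{\gamma_{L}(z-y)\gamma_{L}(z-y')}{\Gamma_{L}(z)}\,dz.
\]
Evaluating the Gaussian integral,
\[
\mathcal{K}(y,y')=\prod_{i=1}^{n}\frac{L+s_{i}}{\sqrt{L(L+2s_{i})}}\exp\left(\frac{(L+s_{i})y_{i}y_{i}'-\frac{1}{2}s_{i}(y_{i}^{2}+y_{i}'^{2})}{L(L+2s_{i})}\right).
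\]
Each prefactor is at least $1$. Take $f(y)=F(y)\exp\big(\sum_{i}\frac{s_{i}y_{i}^{2}}{2L(L+2s_{i})}\big)$, so that $|f|^{2}\leq|F|^{2}e^{Q/L^{2}}$. We obtain the inequality in (\ref{eq:dual}) with $T$ replaced by the diagonal matrix $T_{0}$ with entries $\frac{L+s_{i}}{L(L+2s_{i})}\geq\frac{1}{2L}$. For $0\preceq T\preceq T_{0}$, the kernel
\[
e^{\langle y,T_{0}y'\rangle}-e^{\langle y,Ty'\rangle}=e^{\langle y,Ty'\rangle}\big(e^{\langle y,(T_{0}-T)y'\rangle}-1\big)
\]
is positive semidefinite by the Schur product theorem, and (\ref{eq:dual}) follows.
\end{proof}

\begin{thm}
\label{thm:fourier}There is an absolute constant $c_{0}>0$ such that if $\mu$ is stable, $\sigma>0$, and $0<t\leq c_{0}/(\lambda\log n)$, then
\[
\big|\E e^{it\|X-Y\|^{2}}\big|\leq3e^{-t^{2}\sigma^{2}/2}+\frac{16\lambda^{2}}{\sigma^{2}}.
\]
\end{thm}

\begin{proof}
We have $\E Q(Y)=\sigma^{2}$, and Lemma \ref{lem:poincare} gives $\Var Q(Y)\leq4\lambda\sum_{i}s_{i}^{3}\leq4\lambda^{2}\sigma^{2}$. So $Q(Y)<\sigma^{2}/2$ with probability at most $16\lambda^{2}/\sigma^{2}$. Put $\theta=2t$ and
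\[
f(y)=e^{it\|y\|^{2}}\mathbf{1}_{Q(y)\geq\sigma^{2}/2},\qquad h(x)=\E\big[f(Y)e^{-i\theta\langle x,Y\rangle}\big].
\]
It suffices to show that $\E|h(X)|\leq3e^{-t^{2}\sigma^{2}/2}$.

Let $L=1/(8\theta)$ and $L'=2/\theta$. Both are at least $1000\lambda\log n$ if $c_{0}$ is small. We have $h=P_{L}g$, where
\[
g(z)=\E\big[f(Y)e^{-i\theta\langle z,Y\rangle+L\theta^{2}\|Y\|^{2}/2}\big].
\]
Set $F=fe^{-\theta^{2}Q/2}$ and $T=\theta^{2}(\Sigma+LI)$. The formula for the characteristic function of $\Gamma_{L}$ gives
\[
\int|g|^{2}d\Gamma_{L}=\E\big[F(Y)\overline{F(Y')}e^{\langle Y,TY'\rangle}\big].
\]
Note that $T\preceq2L\theta^{2}I=I/(2L')$. Apply (\ref{eq:comparison}) with $L$, and then (\ref{eq:dual}) with $L'$:
\[
\E|h(X)|^{2}\leq\Lambda(L)\Lambda(L')\,\E\big[|f(Y)|^{2}e^{-3\theta^{2}Q(Y)/4}\big]\leq\exp\Big(2+513C_{0}\lambda\theta^{3}\sigma^{2}-\frac{3}{8}\theta^{2}\sigma^{2}\Big).
\]
For small $c_{0}$ we have $513C_{0}\lambda\theta\leq1/8$, and the right side is at most $e^{2-\theta^{2}\sigma^{2}/4}=e^{2-t^{2}\sigma^{2}}$. Taking square roots finishes the proof.
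\end{proof}

\section{Subsets of $\{0,1\}^{n}$ Without $k$ Equidistant Points}\label{sec:final}

Theorem \ref{thm:fourier} shows that $\|X-Y\|^{2}$ cannot avoid a progression of short intervals whose spacing is at most $\sigma$. We use this to build one small set of distances that serves for all stable measures, and then carry out the Ramsey argument.

We need Selberg's minorant \cite[Chapter 1]{M}: for an arc $J\subset\R/\mathbb{Z}$ and an integer $N\geq1$, there is a real trigonometric polynomial $\tau\leq\mathbf{1}_{J}$ of degree at most $N$ with integral $|J|-1/(N+1)$. Its Fourier coefficients are bounded in absolute value by $\int|\tau|\leq|J|+1/(N+1)$.

\begin{lem}
\label{lem:list}There is a set $\mathcal{T}\subset\{0,\dots,n\}$, depending only on $n$ and $\lambda$, such that $|\mathcal{T}|=O(\lambda\sqrt{n}\log^{2}n)$ and
\[
\Prob\big(\|X-Y\|^{2}\in\mathcal{T}\big)\geq n^{-1/2}
\]
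whenever $X,Y$ are independent samples from a stable measure on $\{0,1\}^{n}$.
\end{lem}

\begin{proof}
Let $\ell$ be the least power of two with $\ell\geq\max(100,2\pi/c_{0})\lambda\log n$. Let $\mathcal{T}$ consist of the integers $d\in[0,n]$ such that either $d\leq16\ell\sqrt{n}$, or
\begin{equation}
d\leq16q\sqrt{n}\quad\text{and}\quad\operatorname{dist}(d,q\mathbb{Z})\leq\ell\label{eq:list}
\end{equation}
for some power of two $q\in[4\ell,n]$. There are $O(\log n)$ choices of $q$, each contributing $O(\ell\sqrt{n})$ integers, so $\mathcal{T}$ has the stated size.

Take a stable measure, normalized by an isometry as in Section \ref{sec:stable}, and write $d=\|X-Y\|^{2}$. Then $\E d=2R$. If $R\leq4\ell\sqrt{n}$, Markov's inequality gives $\Prob(d\in\mathcal{T})\geq1/2$. Otherwise, let $q$ be the power of two with $q\leq R/\sqrt{n}<2q$. It satisfies
\[
4\ell\leq q\leq\min(\sigma,\sqrt{n}/4).
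\]
Put $N=q/\ell-1$. For $1\leq j\leq N$ we have $2\pi j/q\leq c_{0}/(\lambda\log n)$, so Theorem \ref{thm:fourier} gives
\[
\sum_{j=1}^{N}\big|\E e^{2\pi ijd/q}\big|\leq3\sum_{j\geq1}e^{-2\pi^{2}j^{2}}+\frac{16\lambda^{2}}{\ell q}\leq\frac{1}{12}.
\]
Selberg's minorant for $J=[-\ell/q,\ell/q]$ has constant term $\ell/q$, and all its coefficients are at most $3\ell/q$ in absolute value. Hence
\[
\Prob\big(\operatorname{dist}(d,q\mathbb{Z})\leq\ell\big)\geq\E\tau(d/q)\geq\frac{\ell}{q}\Big(1-\frac{6}{12}\Big)=\frac{\ell}{2q}.
\]
Next, $\E\|X\|^{2}=R$, and (\ref{eq:polynomial}) gives $\Var\|X\|^{2}\leq4\lambda R$. Since $d\leq2\|X\|^{2}+2\|Y\|^{2}$, Chebyshev's inequality shows that
\[
\Prob(d>8R)\leq2\,\Prob(\|X\|^{2}>2R)\leq\frac{8\lambda}{R}\leq\frac{\ell}{4q}.
\]
As $8R<16q\sqrt{n}$, condition (\ref{eq:list}) holds with probability at least $\ell/(4q)\geq n^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equidistant}]
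By increasing $C$, we may assume that $n$ is large. Choose
\[
\lambda=\frac{n^{1/4}}{\sqrt{k}\log n}.
\]
If $\lambda<1$, then $\sqrt{k}\,n^{3/4}\log^{2}n>n$ and the theorem is trivial. So assume that $\lambda\geq1$ and that $A$ is nonempty, and take $\mathcal{T}$ from Lemma \ref{lem:list}.

For nonempty $B\subset A$ and $d\geq1$, let $\omega_{d}(B)$ be the largest size of a subset of $B$ in which all distinct points are at squared distance $d$. Then $1\leq\omega_{d}(B)\leq k-1$. Put
\[
w(B)=\sum_{d\in\mathcal{T}\setminus\{0\}}\big(\omega_{d}(B)-1\big),
\]
so that $0\leq w(B)\leq(k-2)|\mathcal{T}|$. We claim that if $V(B)>2\log n$, then there is a nonempty $B'\subset B$ with
\begin{equation}
w(B')\leq w(B)-1\quad\text{and}\quad V(B')\geq V(B)-2\log n.\label{eq:step}
\end{equation}

Let $\mu$ attain $V(B)$, and let $X,Y$ be independent samples from $\mu$. Since $V(\{x\})=0$, inequality (\ref{eq:restriction}) shows that every atom of $\mu$ is at most $e^{-V(B)}<n^{-2}$. Thus $\Prob(X=Y)<n^{-2}$. The measure $\mu$ is stable by Lemma \ref{lem:potential}, so Lemma \ref{lem:list} provides a nonzero $d\in\mathcal{T}$ with
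\[
\Prob\big(\|X-Y\|^{2}=d\big)\geq\frac{n^{-1/2}-n^{-2}}{n}\geq n^{-2}.
\]
Hence for some $x\in B$, the set $B'=\{y\in B:\|x-y\|^{2}=d\}$ has $\mu(B')\geq n^{-2}$. By (\ref{eq:restriction}), $V(B')\geq V(B)-2\log n$. A subset of $B'$ with all squared distances equal to $d$ can be enlarged by adding $x$, so $\omega_{d}(B')\leq\omega_{d}(B)-1$. No other term of $w$ increases, and (\ref{eq:step}) follows.

Starting from $A$, this step can be performed at most $w(A)$ times, so
\[
V(A)\leq2\big(w(A)+1\big)\log n\leq2k|\mathcal{T}|\log n.
\]
By Lemma \ref{lem:potential} and the choice of $\lambda$,
\[
\log|A|\leq\frac{n\log n}{\lambda}+O\big(k\lambda\sqrt{n}\log^{3}n\big)=O\big(\sqrt{k}\,n^{3/4}\log^{2}n\big).\qedhere
\]
\end{proof}

\end{document}
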